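\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\title[Base loci of nef divisors on quasi-log schemes]
{Base loci of nef divisors on quasi-log schemes and the optimal
Reid--Fukuda bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Bs}{\operatorname{Bs}}
\newcommand{\Nqklt}{\operatorname{Nqklt}}
\newcommand{\Nlc}{\operatorname{Nlc}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\init}{\operatorname{in}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{say}[thm]{}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

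\begin{document}

\begin{abstract}
We determine the base locus of $|mL|$ in the setting of the basepoint-free
theorem of Reid--Fukuda type, with no assumption on the non-qlc locus.
The description holds for every $m\geq q+\nu$, where $\nu$ is a numerical
dimension of $L$, and this bound is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Consider a ruled surface $X$ over an elliptic curve with a section $C_0$
such that $C_0^2=-1$, and put $\Delta=\frac32C_0$. Then $-(K_X+\Delta)$ is
ample and the non-lc locus of $(X,\Delta)$ is $C_0$. If $L$ is a fiber of the
ruling, then $L|_{C_0}$ has one base point, and the base locus of $|L|$ is the
whole fiber through that point. If $L$ is the pull-back of a non-torsion
divisor of degree zero, then no positive multiple of $L$ has a nonzero
section. So base points on the non-lc locus can create base points far away
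from it. In both cases, however, they spread only along curves on which $L$
has degree zero. We will show that this is what always happens.

Let $\pi\colon X\to S$ be a proper morphism and let $L$ be a Cartier divisor
on $X$. An irreducible curve $\Gamma\subset X$ is {\em $L$-trivial} if
$\pi(\Gamma)$ is a point and $L\cdot\Gamma=0$. Two closed points are in the
same {\em $L$-class} if they are equal or are joined by a connected chain of
$L$-trivial curves (cf.~\cite{eight}). For $T\subset X$, we write $T^L$ for
the union of the $L$-classes that meet $T$. For a coherent subsheaf
$\mathcal F$ of a line bundle $\mathcal L$, we write $\Bs_\pi\mathcal F$ for
the support of the cokernel of $\pi^*\pi_*\mathcal F\to\mathcal L$.
Our main result is as follows.

\begin{thm}[Base locus theorem for quasi-log schemes]\label{main}
Let $[X,\omega]$ be a quasi-log scheme, $\pi\colon X\to S$ a proper morphism,
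$L$ a $\pi$-nef Cartier divisor on $X$, and $q$ a real number such that
$qL-\omega$ is $\pi$-nef. Let $W$ be the union of $X_{-\infty}$ and a possibly
empty set of qlc strata, with its natural scheme structure
{\em(}see {\em\ref{unions})}. Suppose that $(qL-\omega)|_C$ is $\pi$-big for
every qlc stratum $C\not\subset W$. Let $\nu$ be the largest dimension of a
closed subvariety $Z\not\subset W$ of a fiber of $\pi$ with
$L^{\dim Z}\cdot Z>0$ {\em(}and $\nu=0$ if there is none{\em)}.
Then, for every integer $m\geq q+\nu$,
\begin{itemize}
\item[(i)] $\Bs_\pi\bigl(\cI_W\otimes\cO_X(mL)\bigr)=W^L$, and
\item[(ii)] $\Bs_\pi\cO_X(mL)=\bigl(\Bs_\pi\cO_W(mL)\bigr)^L$.
\end{itemize}
\end{thm}

Nothing is assumed about the sections of $\cO_W(mL)$, and $L$ need not be
semi-ample. Part (i) shows in particular that $W^L$ is Zariski closed, and
that the base locus in (i) is independent of $m$ and is determined
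numerically. Observe that $\nu\leq\dim(X\setminus W)$ when $W\ne X$, and that
$\nu$ is at most the largest dimension of a fiber of $\pi$.
Taking $W=X_{-\infty}$, we get:

\begin{thm}[Reid--Fukuda type theorem with the optimal bound]\label{rf}
Let $[X,\omega]$ be a quasi-log scheme, $\pi\colon X\to S$ a proper morphism,
and $L$ a $\pi$-nef Cartier divisor. Suppose that $qL-\omega$ is nef and log
big over $S$ with respect to $[X,\omega]$ for a real number $q$. Let $m$ be an
integer with $m\geq q+\dim(X\setminus X_{-\infty})$. Then $\cO_X(mL)$ is
$\pi$-generated if and only if $\cO_{X_{-\infty}}(mL)$ is $\pi$-generated.
\end{thm}

The basepoint-free theorem of Reid--Fukuda type assumes that
$\cO_{X_{-\infty}}(mL)$ is $\pi$-generated for all large $m$ and concludes the
same for $\cO_X(mL)$. Ambro announced it in \cite[Theorem 7.2]{ambro}. Fujino
proved it for projective $\pi$ in \cite[Theorem 1.1]{f-rf}, and later for
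proper $\pi$ in \cite[Theorem 1.1]{f-ql}. Theorem \ref{main} removes the
assumption on $X_{-\infty}$, allows strata on which $qL-\omega$ is not big,
and replaces ``all large $m$'' by an explicit range.

\begin{rem}\label{rem-sharp}
The bound $q+\nu$ cannot be replaced by $q+\nu-\varepsilon$ for any
$\varepsilon>0$. This is so in every positive dimension, for arbitrarily large
$q$, and already for ample divisors on smooth projective varieties
(see Example \ref{sharp}).
\end{rem}

For log canonical pairs, the statement reads:

\begin{thm}[Optimal effective freeness for log canonical pairs]\label{lc}
Let $(X,\Delta)$ be a log canonical pair and let $\pi\colon X\to S$ be a proper
morphism whose fibers have dimension at most $n$. Let $L$ be a $\pi$-nef
Cartier divisor such that $qL-(K_X+\Delta)$ is nef and log big over $S$ with
respect to $(X,\Delta)$ for a real number $q$. Then $\cO_X(mL)$ is
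$\pi$-generated for every integer $m\geq q+n$.
\end{thm}

Effective results for nef $L$ go back to Koll\'ar \cite{kollar}, who treated
klt pairs. They were extended to log canonical pairs in \cite{f-eff} and to
quasi-log canonical pairs in \cite{f-kollar}. These papers assume projectivity
and produce a free multiple of $L$ whose size is factorial in the dimension.

We can also allow arbitrary singularities and drop log bigness.

\begin{thm}\label{pairs}
Let $X$ be a normal variety, $\Delta$ an effective $\mathbb R$-divisor with
$K_X+\Delta$ $\mathbb R$-Cartier, and $\pi\colon X\to S$ a proper morphism whose
fibers have dimension at most $n$. Let $L$ be a $\pi$-nef Cartier divisor such
that $qL-(K_X+\Delta)$ is $\pi$-nef and $\pi$-big. Let $W$ be the
scheme-theoretic union of the non-lc locus $\Nlc(X,\Delta)$ and the lc centers
on which $qL-(K_X+\Delta)$ is not $\pi$-big. Then
$\Bs_\pi\cO_X(mL)=(\Bs_\pi\cO_W(mL))^L$ for every integer $m\geq q+n$.
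\end{thm}

Let us say where the methods come from.

\begin{rem}\label{credit}
The passage from quasi-log schemes to smooth varieties rests on Fujino's
structure theorems in \cite{f-ql} and \cite{f-hyp}, and follows the plan of
\cite{f-ql}. We then run Shokurov's nonvanishing argument \cite{shokurov},
measuring singularities only along one $L$-class. This frees that class from
base points for large $m$.

For the bound we adapt the method of OpenAI's proof of Fujita's freeness
conjecture \cite{openai}, which concerns ample divisors on smooth projective
varieties (for earlier bounds see \cite{as} and \cite{han}). The following
ideas are from \cite{openai}: minimizing an exponential sum over bases and
valuations, reading off a divisor from its gradient, estimating the first
variation along a center by the Brunn--Minkowski inequality, and encoding
orders of vanishing by a family of ideals. Moving to a general point and
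specializing back goes back to \cite{as}.

Three changes are needed here. First, we sum over sections of all degrees up to
a large bound and also minimize over the rate of decay of the weights. This
gives a divisor of degree less than $\nu+\varepsilon$, where \cite{openai} gives
degree less than $\dim X+1$. Second, since $L$ is only nef, we count sections on
a center by means of an integer-valued polynomial supplied by the vanishing
theorem. Third, our boundaries are not effective, so log canonical thresholds
are not semicontinuous, and Lemma \ref{semi} provides a substitute. No result
of \cite{openai} is used without proof.
\end{rem}

Section \ref{sec2} collects standard facts and a counting lemma. In Section
\ref{sec3} we prepare what we need about quasi-log schemes. In Section
\ref{sec4} we introduce the smooth pairs attached to an $L$-class. Theorem
\ref{main} and its consequences are proved in Section \ref{sec5}.

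Schemes are separated and of finite type over $\mathbb C$, varieties are
integral, and points are closed. We put $\mathbb N=\{0,1,2,\dots\}$, and $|u|$
is the sum of the coordinates of $u\in\mathbb R^d_{\geq0}$. The pull-back of $L$
to any scheme over $X$ is again written $L$. Other notation is as in
\cite{f-found}.

\section{Preliminaries}\label{sec2}

\begin{say}[Sections and $L$-classes]\label{classes}
A section of a line bundle of degree zero on a complete integral curve is
either zero or nowhere zero. Hence a section of $\cO_X(mL)$ that vanishes at
one point of an $L$-class vanishes at every point of it.
\end{say}

\begin{say}[Resolutions and vanishing]\label{resol}
Let $V$ be a smooth variety. A {\em log resolution} of some divisors and
nonzero ideals on $V$ is a projective birational morphism $\mu\colon V'\to V$
from a smooth variety which makes the ideals invertible, such that the
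exceptional locus and all the preimages lie in a simple normal crossing divisor
$\sum E_\alpha$. Since $V$ is smooth, there is an effective $\mu$-exceptional
divisor $F$ such that $-F$ is $\mu$-ample. The {\em crepant pull-back} of an
$\mathbb R$-divisor $B$ is defined by $K_{V'}+B'=\mu^*(K_V+B)$.

We use the Kawamata--Viehweg vanishing theorem in the following form. Suppose
that $V$ is projective over an affine scheme $S$, that $\Delta$ is an
$\mathbb R$-divisor with simple normal crossing support and coefficients in
$[0,1]$, and that $D$ is a Cartier divisor with $D-(K_V+\Delta)$ ample over $S$.
Then $H^i(V,\cO_V(D))=0$ for $i>0$.

Suppose that divisors and nonzero ideals on $V$ move in an algebraic family. By
generic smoothness, a log resolution of the total space restricts to log
resolutions of the fibers over a dense open subset of the base. By noetherian
induction, all the members are therefore resolved in finitely many smooth
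families, with relatively simple normal crossing divisors.
\end{say}

\begin{say}[Valuations]\label{vals}
Let $B$ be an $\mathbb R$-divisor, not necessarily effective, on a smooth
projective variety $V$. By a {\em valuation} we mean a quasi-monomial valuation
of $\mathbb C(V)$, that is, one which is monomial with nonnegative real weights
in regular parameters on some smooth birational model. The trivial valuation is
allowed. Its {\em center} is regarded as a closed subvariety. We write $A(v)$ for
the log discrepancy of $v$ with respect to $(V,B)$, and $A(E)=A(\ord_E)$ for a
prime divisor $E$ over $V$. On a log resolution of $B$ we have
\begin{equation}\label{retract}
A(v)\geq\sum_\alpha v(E_\alpha)A(E_\alpha),
\end{equation}
with equality when $v$ is monomial with respect to $\sum E_\alpha$
(see \cite[Section 5]{jm}).

Let $\mathfrak a$ be a nonzero ideal and let $c\geq0$. We say that
$(V,B,\mathfrak a^c)$ is {\em sub klt at} $y\in V$ if
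$A(E)>c\ord_E\mathfrak a$ for every $E$ whose center contains $y$. By
\eqref{retract}, this can be checked on one log resolution, and it implies
$A(v)>c\,v(\mathfrak a)$ for every $v$ with $v(\mathfrak a)>0$ whose center
contains $y$. We omit $\mathfrak a^c$ if $\mathfrak a=\cO_V$, and use the same
definition for non-complete $V$.
\end{say}

The last item of this section is a weighted form of the lattice point count
used in \cite{openai}.

\begin{lem}\label{count}
Let $d$ and $b\leq J$ be positive integers, let $\gamma>0$, and let $0<\rho<1$.
Let $\Gamma_0\subset\dots\subset\Gamma_J$ and $\Lambda$ be finite subsets of
$\mathbb N^d$ such that $d!\,\#\Lambda\geq\gamma^d$ and
$$
\Gamma_j+\Lambda+\{0,1\}^d\subset\Gamma_{j+b}\qquad(0\leq j\leq J-b).
$$
For $u\in\Gamma_J$, let $j(u)$ be the least $j$ with $u\in\Gamma_j$. Then
$$
\sum_{u\in\Gamma_J}\Bigl(|u|+\frac d2\Bigr)\rho^{j(u)}\geq
\frac{d\gamma}{\rho^{-b}-1}
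\Bigl(\sum_{u\in\Gamma_J}\rho^{j(u)}-\rho^{J-b+1}\#\Gamma_J\Bigr).
$$
\end{lem}

\begin{proof}
We put $\Gamma_j=\Gamma_J$ for $j>J$, and
$$
\Omega_j=\Gamma_j+[0,1]^d,\qquad r_j=(d!\,\#\Gamma_j)^{1/d},\qquad
x_j=\frac{r_j^{d+1}}{(d+1)!}.
$$
Among the subsets of $\mathbb R^d_{\geq0}$ of volume $r_j^d/d!$, the simplex
$\{|y|\leq r_j\}$ minimizes the integral of $|y|$. Thus
$$
\sum_{u\in\Gamma_j}\Bigl(|u|+\frac d2\Bigr)=\int_{\Omega_j}|y|\,dy\geq d\,x_j.
$$
Let $j\leq J-b$. Then $\Omega_j+(\Lambda+[0,1]^d)\subset\Omega_{j+b}$. If
$\Gamma_j\neq\emptyset$, the Brunn--Minkowski inequality gives
$r_{j+b}\geq r_j+\gamma$, and so $x_{j+b}-x_j\geq\gamma\,\#\Gamma_j$. The last
inequality is trivial if $\Gamma_j=\emptyset$. For all $j$ we have
$x_{j+b}\geq x_j$. Therefore
$$
(\rho^{-b}-1)\sum_{j\geq0}\rho^jx_j\geq\sum_{j\geq0}\rho^j(x_{j+b}-x_j)
\geq\gamma\sum_{j=0}^{J-b}\rho^j\#\Gamma_j.
$$
Since $\rho^{j(u)}=(1-\rho)\sum_{j\geq j(u)}\rho^j$, the left-hand side in the
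lemma is at least $d(1-\rho)\sum_{j\geq 0}\rho^jx_j$, and
$\sum_u\rho^{j(u)}=(1-\rho)\sum_{j\geq0}\rho^j\#\Gamma_j$. In the last
expression the terms with $j>J-b$ contribute at most
$\rho^{J-b+1}\#\Gamma_J$. The lemma follows.
\end{proof}

\section{On unions of qlc strata}\label{sec3}

We use quasi-log schemes as defined in \cite[Definition 3.3]{f-rf}. Thus
$[X,\omega]$ comes with a proper morphism $f\colon(Y,B_Y)\to X$ from a globally
embedded simple normal crossing pair such that
$f^*\omega\sim_{\mathbb R}K_Y+B_Y$ and pull-back of functions gives
$$
\cI_{X_{-\infty}}\simeq f_*\cO_Y(D_Y),\qquad
D_Y=\lceil-(B_Y^{<1})\rceil-\lfloor B_Y^{>1}\rfloor.
$$
The qlc strata are the images of strata of $(Y,B_Y)$ that are not contained in
$X_{-\infty}$. A $\pi$-nef divisor is {\em nef and log big} over $S$ if it is
$\pi$-big on each of them. We first state the known results that we need.

\begin{say}[Adjunction]\label{unions}
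Let $X'$ be the union of $X_{-\infty}$ and some qlc strata. By
\cite[Proposition 4.1]{f-pull}, we may choose $f$ so that the union $Y'$ of the
strata mapped into $X'$ is a union of irreducible components of $Y$. This can
be arranged for finitely many $X'$ at once. Put $Y''=Y-Y'$. By
\cite[Theorem 3.8]{f-rf} and its proof, the ideal
$\cI_{X'}=f_*\cO_{Y''}(D_Y-Y')$ defines a scheme structure on $X'$, and
restriction to $Y'$ gives
\begin{equation}\label{quot}
\cI_{X_{-\infty}}/\cI_{X'}\simeq f_*\cO_{Y'}(D_Y).
\end{equation}
If $X'\neq X_{-\infty}$, then $[X',\omega|_{X'}]$ is a quasi-log scheme with
non-qlc locus $X_{-\infty}$, whose qlc strata are those of $[X,\omega]$ lying in
$X'$. Since $Y'$ is reduced, \eqref{quot} shows that $\cI_{X'}$ consists of the
sections of $\cI_{X_{-\infty}}$ that vanish at every point of $X'$. When we use
all the qlc strata that are not irreducible components of $X$, the scheme $X'$
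is denoted by $\Nqklt(X,\omega)$.
\end{say}

\begin{say}[{\cite[Lemma 3.14]{f-rf}}]\label{dagger}
Let $X^\dag$ be the reduced closure of $X\setminus X_{-\infty}$. Then
$[X^\dag,\omega|_{X^\dag}]$ is a quasi-log scheme with the same qlc strata as
$[X,\omega]$, and $\cO_X\to\cO_{X^\dag}$ maps $\cI_{X_{-\infty}}$ isomorphically
onto the ideal of its non-qlc locus.
\end{say}

\begin{thm}[{\cite[Theorem 5.7.3]{f-found}}]\label{sncvan}
Let $(Y,\Delta)$ be a globally embedded simple normal crossing pair, with
$\Delta$ a boundary $\mathbb R$-divisor, and let $f\colon Y\to X$ and
$\pi\colon X\to S$ be proper. Let $D$ be a Cartier divisor with
$D-(K_Y+\Delta)\sim_{\mathbb R}f^*H$, where $H$ is $\pi$-nef and is $\pi$-big on
the image of every stratum of $(Y,\Delta)$. Then $R^i\pi_*(f_*\cO_Y(D))=0$ for
$i>0$.
\end{thm}

\begin{thm}[Fujino]\label{structure}
Let $[C,\omega]$ be a quasi-log scheme such that $C$ is a variety. Then there
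are a proper birational morphism $p\colon V\to C$ from a smooth
quasi-projective variety and $\mathbb R$-divisors $B$ and $M$ on $V$ such that
\begin{itemize}
\item[(i)] $K_V+B+M\sim_{\mathbb R}p^*\omega$, the support of $B$ is a simple
normal crossing divisor, and $M$ has nonnegative degree on every complete
curve, and
\item[(ii)] $p(\Supp B^{\geq1})\subset\Nqklt(C,\omega)$ and
$p_*\cO_V(-\lfloor B\rfloor)\subset\cI_{\Nqklt(C,\omega)}$.
\end{itemize}
\end{thm}

This is \cite[Theorem 1.3]{f-ql}, applied to the quasi-log structure on the
normalization of $C$ given by \cite[Theorem 1.9]{f-hyp}.

In the next two lemmas we are in the situation of Theorem \ref{main} and $S$ is
affine. The first is a small variant of \cite[Theorem 3.8 (ii)]{f-rf}, with the
same proof.

\begin{lem}\label{van}
Let $X'$ be the union of $W$ and some qlc strata. Then
$H^1(X,\cI_{X'}\otimes\cO_X(mL))=0$ for every integer $m\geq q$.
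\end{lem}

\begin{proof}
In the notation of \ref{unions}, put $\Delta=(\{B_Y\}+B_Y^{=1})|_{Y''}$. Then
$$
(mL+D_Y-Y')|_{Y''}-(K_{Y''}+\Delta)\sim_{\mathbb R}f^*(mL-\omega)|_{Y''}.
$$
A stratum of $(Y'',\Delta)$ is a stratum of $(Y,B_Y)$ not contained in $Y'$. So
its image is a qlc stratum not contained in $W$. The $\pi$-nef divisor
$mL-\omega=(m-q)L+(qL-\omega)$ is $\pi$-big on such a stratum, and Theorem
\ref{sncvan} applies.
\end{proof}

\begin{lem}\label{extend}
Let $C\not\subset W$ be a qlc stratum. Let $X_0$ be the union of $X_{-\infty}$
and the qlc strata properly contained in $C$. Then $[C,\omega|_C]$ has a
quasi-log structure such that $\Nqklt(C,\omega|_C)=C\cap X_0$ as sets and, for
every integer $m\geq q$, every global section of
$\cI_{\Nqklt(C,\omega|_C)}\otimes\cO_C(mL)$ extends to a global section of
$\cI_W\otimes\cO_X(mL)$.
\end{lem}

\begin{proof}
Put $X_1=X_{-\infty}\cup C$, $W_0=W\cup X_0$, and $W_1=W\cup X_1$. We apply
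\ref{unions} and then \ref{dagger} to $X_1$, and obtain a quasi-log structure on
$C$. By the description of the ideals at the end of \ref{unions}, restriction
to $C$ identifies $\cI_{X_0}/\cI_{X_1}$ with $\cI_{\Nqklt(C,\omega|_C)}$.

We choose $f$ as in \ref{unions} for $X_0$, $X_1$, $W_0$, and $W_1$. Let $Y_0$
(resp.~$Y_W$) be the union of the components of $Y$ mapped into $X_0$
(resp.~$W_0$), and let $Y_C$ be the union of those mapped onto $C$. The
components mapped into $X_1$ and $W_1$ form $Y_0+Y_C$ and $Y_W+Y_C$,
respectively. So \eqref{quot} gives
$$
\cI_{X_0}/\cI_{X_1}\simeq f_*\cO_{Y_C}(D_Y-Y_0),\qquad
\cI_{W_0}/\cI_{W_1}\simeq f_*\cO_{Y_C}(D_Y-Y_W).
$$
Suppose that a component $Y_a$ of $Y_C$ meets a component $Y_b$ of $Y_W$, and
let $T$ be a component of $Y_a\cap Y_b$. It is a stratum with
$f(T)\subset C\cap W_0\subsetneq C$. Hence $f(T)\subset X_0$, and so
$T\subset Y_0$. The only components of $Y$ containing $T$ are $Y_a$ and $Y_b$.
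Thus $Y_b\subset Y_0$. This proves $Y_W|_{Y_C}=Y_0|_{Y_C}$, so that
$\cI_{W_0}/\cI_{W_1}\to\cI_{X_0}/\cI_{X_1}$ is an isomorphism. By Lemma
\ref{van} for $W_1$, the given section lifts to
$\cI_{W_0}\otimes\cO_X(mL)\subset\cI_W\otimes\cO_X(mL)$.
\end{proof}

\section{On smooth pairs attached to an $L$-class}\label{sec4}

Throughout this section we are in the situation of Theorem \ref{main}, $S$ is
affine, and $\Sigma$ is an $L$-class disjoint from $W$. We do not need to know
that $\Sigma$ is closed. For a morphism $h\colon V\to X$ we put
$\Sigma_V=h^{-1}(\Sigma)$. For an $\mathbb R$-divisor $B$ on a smooth variety $V$
over $X$ we put
$$
H_m(V,B)=H^0(V,\cO_V(mL-\lfloor B\rfloor)),
$$
and regard it as a space of rational sections of $\cO_V(mL)$.

\begin{defn}[$\Sigma$-pairs]\label{pairdef}
Let $r\geq q$. A {\em $\Sigma$-pair $(V,B)$ of level $r$} consists of a smooth
variety $V$ projective over $S$, an $S$-morphism $h\colon V\to X$, and an
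$\mathbb R$-divisor $B$ with simple normal crossing support such that
\begin{itemize}
\item[(1)] $\Sigma_V\neq\emptyset$ and $\Sigma_V\cap\Supp B^{\geq1}=\emptyset$,
\item[(2)] $rL-(K_V+B)$ is ample over $S$, and
\item[(3)] for every integer $m\geq r$, every element of $H_m(V,B)$ is the
pull-back of an element of $H^0(X,\cI_W\otimes\cO_X(mL))$.
\end{itemize}
It is {\em vertical} if $\pi(h(V))$ is a point, in which case $V$ is projective.
A $\Sigma$-pair $(Z,B_Z)$ of level $r'\geq r$ is {\em subordinate} to $(V,B)$ if
there is a morphism $Z\to V$ over $X$ such that, for every integer $m\geq r'$,
every element of $H_m(Z,B_Z)$ is the pull-back of an element of $H_m(V,B)$.
\end{defn}

By (1), $(V,B)$ is sub klt at every point of $\Sigma_V$. By (3), the elements of
$H_m(V,B)$ are regular sections of $\cO_V(mL)$ for $m\geq r$, although $B$ may
have negative coefficients. Subordination is transitive.

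\begin{lem}\label{exist}
There is a $\Sigma$-pair of level $q$.
\end{lem}

\begin{proof}
Let $C$ be minimal among the qlc strata that meet $\Sigma$. Then
$C\not\subset W$, and the set $X_0$ of Lemma \ref{extend} is disjoint from
$\Sigma$. Theorem \ref{structure} for $[C,\omega|_C]$ gives a pair $(V_1,B_1)$.
The variety $V_1$ is quasi-projective and proper over $S$, hence projective over
$S$. Conditions (1) and (3) hold by Theorem \ref{structure} (ii) and Lemma
\ref{extend}, and $qL-(K_{V_1}+B_1)$ is nef and big over $S$. By Kodaira's
lemma, there is an effective $\mathbb R$-divisor $G$ such that
$qL-(K_{V_1}+B_1+\varepsilon G)$ is ample over $S$ for all small
$\varepsilon>0$. Take a log resolution $\mu\colon V\to V_1$ of $B_1$ and $G$,
with $F$ as in \ref{resol}, and let $B_1'$ be the crepant pull-back of $B_1$.
Put $B=B_1'+\varepsilon\mu^*G+\delta F$ with $0<\delta\ll\varepsilon\ll1$. Then
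(2) holds. Since $\lfloor B\rfloor=\lfloor B_1'\rfloor$, conditions (1) and (3)
are preserved.
\end{proof}

\begin{lem}[Restriction]\label{restrict}
Let $(V,B)$ be a $\Sigma$-pair of level $r$. Let $\mu\colon V'\to V$ be a
projective birational morphism from a smooth variety, and let $B'$ be the
crepant pull-back of $B$. Let $r'\geq r$, and let $\Theta\geq B'$ be an
$\mathbb R$-divisor with simple normal crossing support such that
$r'L-(K_{V'}+\Theta)$ is ample over $S$. Let $E_1,\dots,E_e$ be distinct
components of $\Theta$ with coefficient one, and let $Z$ be a component of their
intersection {\em(}$Z=V'$ if $e=0${\em)}. Suppose that $Z$ meets $\Sigma_{V'}$,
and that every other component of $\Theta$ meeting $Z\cap\Sigma_{V'}$ has
coefficient less than one. Put $\Theta_0=\Theta-\sum E_i$. Then
$(Z,\Theta_0|_Z)$ is a $\Sigma$-pair of level $r'$ subordinate to $(V,B)$.
\end{lem}

\begin{proof}
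Condition (1) holds by assumption and (2) holds by adjunction. Let $m\geq r'$.
Let $Z_i$ be the component of $E_1\cap\dots\cap E_i$ containing $Z$, with
$Z_0=V'$. On $Z_{i-1}$, the divisor $(mL-\lfloor\Theta_0\rfloor)|_{Z_{i-1}}-Z_i$
is the sum of $K_{Z_{i-1}}$, the boundary
$$
(\{\Theta_0\}+E_i+\dots+E_e)|_{Z_{i-1}}-Z_i,
$$
and the restriction of $mL-(K_{V'}+\Theta)$, which is ample over $S$. So its
first cohomology vanishes. Lifting step by step, we see that
$H_m(V',\Theta_0)\to H_m(Z,\Theta_0|_Z)$ is surjective. Each $E_i$ meets
$\Sigma_{V'}$, so its coefficient in $B'$ is less than one. Hence
$\lfloor\Theta_0\rfloor\geq\lfloor B'\rfloor$, and
$H_m(V',\Theta_0)\subset H_m(V,B)$. This gives subordination and (3).
\end{proof}

\begin{lem}[Cutting down]\label{cut}
Let $(V,B)$ be a $\Sigma$-pair of level $r$. Let $r'\geq r$, and let $D$ be an
effective $\mathbb R$-divisor such that $r'L-(K_V+B+D)$ is ample over $S$ and
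$(V,B+D)$ is not sub klt at some point of $\Sigma_V$. Then there is a
$\Sigma$-pair of level $r'$ and of dimension $\dim V-1$ subordinate to $(V,B)$.
\end{lem}

\begin{proof}
On a log resolution $\mu\colon V'\to V$ of $B$ and $D$, write
$B'=\sum b_\alpha E_\alpha$ and $\mu^*D=\sum d_\alpha E_\alpha$. Choose small
positive numbers $c_\alpha$ such that
$$
\mu^*(r'L-K_V-B-tD)-\sum c_\alpha E_\alpha
$$
is ample over $S$ for $t=0,1$, and hence for $0\leq t\leq1$. Consider the
$E_\alpha$ that meet $\Sigma_{V'}$. We may assume that $b_\alpha+c_\alpha<1$ for
all of them, and that the numbers $(1-b_\alpha-c_\alpha)/d_\alpha$ are distinct
for those with $d_\alpha>0$. Let $t$ be the least of these numbers. By
assumption $0<t<1$. We apply Lemma \ref{restrict} to
$\Theta=B'+t\mu^*D+\sum c_\alpha E_\alpha$ and the divisor at which the minimum
is attained.
\end{proof}

The next lemma is Shokurov's nonvanishing argument, carried out along $\Sigma$.

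\begin{lem}[Nonvanishing]\label{nonvan}
There is a vertical $\Sigma$-pair of level $q$. If $(V,B)$ is a vertical
$\Sigma$-pair of any level, then, for all sufficiently large $m$, the space
$H_m(V,B)$ contains a section with no zero on $\Sigma_V$.
\end{lem}

\begin{proof}
Take a $\Sigma$-pair $(V,B)$ of level $q$ of the smallest dimension. If it is
not vertical, then there is a function on $S$ that vanishes at the point
$\pi(\Sigma)$ but not on the whole image of $V$. Let $D$ be a large multiple of
its divisor on $V$. Lemma \ref{cut} with $r'=q$ contradicts the minimality.

We prove the second assertion by induction on $\dim V$. Let $r$ be the level. By
(3) and \ref{classes}, it is enough to find a section that is nonzero at one
point of $\Sigma_V$.

Suppose that $L$ is numerically trivial on $V$. This includes the case
$\dim V=0$. Then $\Sigma_V=V$, so that $\lfloor B\rfloor\leq0$, and $-(K_V+B)$ is
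ample. By the vanishing theorem,
$$
\dim H_m(V,B)=\chi(V,mL-\lfloor B\rfloor)=\chi(V,-\lfloor B\rfloor)
=h^0(V,-\lfloor B\rfloor)>0,
$$
and we are done.

Otherwise, take an ample $\mathbb Q$-divisor $H$ such that $rL-(K_V+B)-H$ is
ample. The number $(tL+H)^{\dim V}$ tends to infinity with $t$. So, for a large
integer $t$, there is an effective $D\sim_{\mathbb Q}tL+H$ whose multiplicity at
a chosen point of $\Sigma_V$ is so large that $(V,B+D)$ is not sub klt there.
Lemma \ref{cut} with $r'=r+t$ gives a subordinate pair of smaller dimension,
which is again vertical. We apply the induction hypothesis to it and lift the
resulting sections to $H_m(V,B)$.
\end{proof}

For a non-effective boundary, a limit of points that are not sub klt may well be
sub klt. For example, on $\mathbb A^1$ the boundary $[\tau]-[0]$ is not sub klt
at $\tau\neq0$, and it is zero for $\tau=0$. Condition (3) restores a weak form
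of semicontinuity. The proof is modeled on that of the restriction theorem for
multiplier ideals (see \cite[Section 9.5]{laz}).

\begin{lem}[Specialization]\label{semi}
Let $(V,B)$ be a vertical $\Sigma$-pair, $T$ a smooth affine curve, $0\in T$, and
$y\colon T\to V$ a morphism with $y(0)\in\Sigma_V$. Let $\mathfrak a$ be an ideal
on $V\times T$ such that $\mathfrak a\otimes\cO(eL)$ is globally generated for
some integer $e\geq0$. Write $\mathfrak a_\tau$ for the ideal it generates on
$V\times\{\tau\}$, and assume $\mathfrak a_0\neq0$. Let $c>0$. If
$(V,B,\mathfrak a_\tau^c)$ is not sub klt at $y(\tau)$ for general $\tau\in T$,
then $(V,B,\mathfrak a_0^c)$ is not sub klt at some point of $\Sigma_V$.
\end{lem}

\begin{proof}
Let $\mu\colon\mathcal V\to V\times T$ be a log resolution of $B\times T$,
$V\times\{0\}$, and $\mathfrak a$, with $F$ as in \ref{resol}. Let $V_0$ be the
strict transform of $V\times\{0\}$. We write
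$\mathfrak a\cO_{\mathcal V}=\cO_{\mathcal V}(-G)$ and
$$
K_{\mathcal V}+V_0+\mathcal B=\mu^*(K_{V\times T}+V\times\{0\}+B\times T).
$$
Put $\Theta=\mathcal B+cG+\delta F$ with $0<\delta\ll1$, and $r'=r+ce$, where $r$
is the level of $(V,B)$. Then $V_0$ is not a component of $\Theta$. Since $eL-G$
is free, $r'L-(K_{\mathcal V}+V_0+\Theta)$ is ample over $T$. By adjunction,
$\mathcal B|_{V_0}$ is the crepant pull-back of $B$. Moreover,
$\mathfrak a_0\cO_{V_0}=\cO_{V_0}(-G|_{V_0})$.

Suppose that the conclusion fails. As $\delta$ is small, every component of
$\Theta|_{V_0}$ meeting $\Sigma_{V_0}$ then has coefficient less than one. By
Lemma \ref{restrict} with $Z=V'=V_0$, the pair $(V_0,\Theta|_{V_0})$ is a
$\Sigma$-pair of level $r'$. By Lemma \ref{nonvan}, for some $m\geq r'$ there is
a section in $H_m(V_0,\Theta|_{V_0})$ with no zero on $\Sigma_{V_0}$. Since
$H^1(\mathcal V,mL-\lfloor\Theta\rfloor-V_0)=0$, it extends to a section
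$s\in H_m(\mathcal V,\Theta)$. We have $\mu_*\Theta\geq B\times T$, and so
$$
s\in H_m(V\times T,B\times T)=H_m(V,B)\otimes_{\mathbb C}H^0(T,\cO_T).
$$
By (3), $s$ is a {\em regular} section of $\cO(mL)$ on $V\times T$. It is nonzero
at $(y(0),0)$, and it vanishes on $\mu(\Supp\Theta^{\geq1})$. For general $\tau$,
the fiber of $\mathcal V$ over $\tau$ is a log resolution of $B$ and
$\mathfrak a_\tau$, on which $\mathcal B$ restricts to the crepant pull-back of
$B$. So the assumption gives $(y(\tau),\tau)\in\mu(\Supp\Theta^{\geq1})$. Thus $s$
vanishes on the graph of $y$, a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec5}

\begin{proof}[Proof of Theorem \ref{main}]
The proof has seven steps. In Steps \ref{s2}--\ref{s4} we construct a
$\Sigma$-pair $(Z,B_Z)$ of level $q+\nu$ by a minimization. In Steps
\ref{s5}--\ref{s7} we show that the multiples of $L$ contract $Z$ to a point,
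which produces the section we want.

\begin{step}[Reductions]\label{s1}
Every $L$-class lies in a fiber of $\pi$, and shrinking $S$ does not increase
$\nu$. So we may assume that $S$ is affine. By \ref{classes}, the left-hand sides
of (i) and (ii) are unions of $L$-classes. By Lemma \ref{van}, the map
$H^0(X,\cO_X(mL))\to H^0(W,\cO_W(mL))$ is surjective. Hence
$W\cap\Bs_\pi\cO_X(mL)=\Bs_\pi\cO_W(mL)$. If (i) holds, then
$\Bs_\pi\cO_X(mL)\subset W^L$, and (ii) follows. The inclusion $\supset$ in (i) is
clear. So we fix an $L$-class $\Sigma$ disjoint from $W$, and it remains to prove:
\begin{itemize}
\item[$(*)$] for every integer $m\geq q+\nu$, some global section of
$\cI_W\otimes\cO_X(mL)$ is nonzero at some point of $\Sigma$.
\end{itemize}

By Lemma \ref{nonvan}, there are a vertical $\Sigma$-pair $(V,B)$ of level $q$, an
integer $k>0$, and $\sigma\in H^0(V,kL)$ such that $U=\{\sigma\neq0\}$ contains
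$\Sigma_V$. We put
$$
R_j=\sigma^{-j}H^0(V,jkL)\subset H^0(U,\cO_U),\qquad R=\bigcup_{j\geq0}R_j.
$$
Then $\mathbb C=R_0\subset R_1\subset\cdots$ and $R_iR_j\subset R_{i+j}$. The pairs
of points not separated by $R_j$ form a decreasing sequence of closed subsets of
$U\times U$. After replacing $\sigma$ by a power, we may therefore assume that
the maps from $U$ to affine spaces given by the $R_j$, $j\geq1$, all have the
same fibers.

The numerical dimension $e$ of $L$ on $V$ is at most $\nu$. Indeed, if $e>0$, let
$Z$ be a general $e$-dimensional complete intersection of very ample divisors on
$V$. Then $L^e\cdot Z>0$ and $h(Z)\not\subset W$, so $h(Z)$ is an $e$-dimensional
subvariety as in the definition of $\nu$. The Iitaka dimension of a nef divisor
is at most its numerical dimension (see \cite[Proposition 2.2]{kawamata}). Hence
\begin{equation}\label{growth}
\dim R_j=O(j^\nu).
\end{equation}
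\end{step}

\begin{step}[Constants]\label{s2}
We choose $\varepsilon>0$ such that $(q-\varepsilon)L-(K_V+B)$ is ample. Then we
choose $\nu'>\nu$ and $\theta,\eta\in(0,1)$ such that
$$
\nu'/\theta<\nu+\varepsilon\qquad\text{and}\qquad\eta^2>\theta.
$$
Let $j_0$ be a positive integer with $j_0k\geq q+\nu$.

\begin{claim}
There is a positive integer $b_0$ with the following property. Let $P$ be an
integer-valued polynomial such that $P(jk)$ is nonnegative and nondecreasing for
integers $j\geq j_0$, and let $d$ be an integer with
$1\leq d\leq\deg P\leq\dim V$. Then there is an integer $l\geq j_0$ such that
$l+d\leq b_0$ and $d!\,P(lk)\geq(\eta k(l+d))^d$.
\end{claim}

\begin{proof}[Proof of Claim]
Fix $l_1\geq j_0+\dim V$ with $l_1\geq\eta(l_1+\dim V)$. If
$d!\,P(l_1k)\geq(l_1k)^d$, then we take $l=l_1$. If not, then the integers $P(jk)$
for $j_0\leq j\leq j_0+\dim V$ are bounded, which leaves finitely many pairs
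$(P,d)$. For each of them every large $l$ satisfies the last inequality in the
Claim, because the leading coefficient of $P$ is at least $1/(\deg P)!$.
\end{proof}

Next we choose $\beta_0>0$ so small that
\begin{equation}\label{beta0}
\eta^2\frac{x}{e^x-1}-\frac{\beta_0}2>\theta\qquad
\text{for }0<x\leq\beta_0kb_0.
\end{equation}
By \eqref{growth}, we have
$\sum_{j\geq0}e^{-\beta kj}\dim(R_j/R_{j-1})=O(\beta^{-\nu})$ as $\beta\to0$, where
$R_{-1}=0$. Since $\nu'>\nu$, we can choose $0<\beta_1<\beta_0$ such that
\begin{equation}\label{beta1}
\beta_1^{\nu'}\sum_{j\geq0}e^{-\beta_1kj}\dim(R_j/R_{j-1})<\beta_0^{\nu'}.
\end{equation}
Finally, we choose an integer $J\geq b_0$ such that $N=\dim R_J$ satisfies
\begin{equation}\label{tail}
e^{-\beta_1k(J-b_0)}N\leq1-\eta.
\end{equation}
\end{step}

\begin{step}[Minimization]\label{s3}
A {\em frame} is a basis $\mathbf f=(f_1,\dots,f_N)$ of $R_J$ whose first
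$\dim R_j$ members span $R_j$ for every $j\leq J$. The least $j$ with $f_i\in R_j$
does not depend on the frame, and we call it $j_i$. For
$\beta\in[\beta_1,\beta_0]$ and a valuation $v$ whose center meets $U$, we put
$$
\Phi(\beta,v,\mathbf f)=\theta A(v)
+\log\sum_{i=1}^Ne^{-\beta(kj_i+v(f_i))}+\nu'\log\beta.
$$
Here $v(f_i)\geq0$, and the sum is at least one because $f_1$ is a constant.

We first minimize over frames. For a nonzero subspace $G\subset R_j$, let $v(G)$
be the least value of $v$ on $G\setminus\{0\}$. For $1\leq i\leq\dim R_j$, let
$\lambda_{j,i}(v)$ be the maximum of $v(G)$ over the $i$-dimensional subspaces of
$R_j$. We call a frame {\em adapted} to $v$ if
$v(\sum c_if_i)=\min\{v(f_i)\mid c_i\neq0\}$ for all constants $c_i$. Adapted
frames exist, since two filtrations of a finite-dimensional vector space have a
common splitting. The $i$-th largest value of $v$ on a basis of $R_j$ is at most
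$\lambda_{j,i}(v)$, with equality for the basis contained in an adapted frame.
Put $\rho=e^{-\beta k}$, $\kappa_j=\rho^j-\rho^{j+1}$ for $j<J$, and
$\kappa_J=\rho^J$. Then $\rho^{j_i}=\sum_{j=j_i}^J\kappa_j$. It follows that
\begin{equation}\label{jump}
\min_{\mathbf f}\Phi(\beta,v,\mathbf f)=\theta A(v)+
\log\sum_{j=0}^J\kappa_j\sum_{i=1}^{\dim R_j}e^{-\beta\lambda_{j,i}(v)}
+\nu'\log\beta,
\end{equation}
and that every adapted frame attains this minimum.

Let $\Phi_0$ be the infimum of $\Phi(\beta,v,\mathbf f)$ over all
$\beta\in[\beta_1,\beta_0]$, all frames, and all $v$ {\em whose center meets}
$\Sigma_V$. We show that it is attained.

Given $\mathbf f$, put $s_i=\sigma^{j_i}f_i\in H^0(V,kj_iL)$. Take a log
resolution $\mu\colon V'\to V$ of $B$ and the $\ddiv(s_i)$, with simple normal
crossing divisor $\sum E_\alpha$. We put $a_\alpha=A(E_\alpha)$ and
$e_{i\alpha}=\ord_{E_\alpha}(s_i)$. For a set $I$ of indices, put
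$E_I=\bigcap_{\alpha\in I}E_\alpha$, with $E_\emptyset=V'$. Let $\mathcal C$ be the
set of vectors $w=(w_\alpha)$ with $w_\alpha\geq0$ such that $E_{\Supp w}$ meets
$\Sigma_{V'}$. This is a finite union of closed coordinate cones. By Definition
\ref{pairdef} (1), $a_\alpha>0$ for every coordinate $w_\alpha$ that is not
identically zero on $\mathcal C$. We put
$$
\varphi(\beta,w)=\theta\sum_\alpha a_\alpha w_\alpha+
\log\sum_ie^{-\beta(kj_i+\sum_\alpha e_{i\alpha}w_\alpha)}+\nu'\log\beta.
$$
If the center of $v$ meets $\Sigma_V$, then $w=(v(E_\alpha))$ lies in $\mathcal C$
and $v(f_i)=v(s_i)=\sum e_{i\alpha}w_\alpha$. So
$\Phi(\beta,v,\mathbf f)\geq\varphi(\beta,w)$ by \eqref{retract}. Conversely, each
$w\in\mathcal C$ comes from a monomial valuation whose center meets $\Sigma_V$ and
for which equality holds. Since
$\varphi\geq\theta\sum a_\alpha w_\alpha+\nu'\log\beta$, the function $\varphi$
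attains its minimum on $[\beta_1,\beta_0]\times\mathcal C$.

The frames form an algebraic variety. By \ref{resol}, we can choose the
resolutions so that the number of the $E_\alpha$ and the numbers $a_\alpha$ and
$e_{i\alpha}$ take only finitely many values as $\mathbf f$ varies. Thus only
finitely many pairs $(\mathcal C,\varphi)$ occur, and $\Phi_0$ is attained.

From now on we fix $\beta$, $\mathbf f$, and $\mu$ such that
$\min_{w\in\mathcal C}\varphi(\beta,w)=\Phi_0$. By \eqref{beta1}, we have
$\varphi(\beta_1,0)<\nu'\log\beta_0\leq\varphi(\beta_0,w)$ for all
$w\in\mathcal C$. Therefore $\beta<\beta_0$.
\end{step}

\begin{step}[A $\Sigma$-pair of level $q+\nu$]\label{s4}
Let $p_1(w),\dots,p_N(w)$ be proportional to the $N$ exponentials in
$\varphi(\beta,w)$, with sum one. We put
$$
D(w)=\frac\beta\theta\sum_ip_i(w)\,\mu^*\ddiv(s_i),\qquad
t(w)=\frac\beta\theta\sum_ip_i(w)\,kj_i.
$$
Then $D(w)\sim_{\mathbb R}t(w)L$. If $w\in\mathcal C$ and
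$\varphi(\beta,w)=\Phi_0$, then $\beta<\beta_0$ gives
$$
0\leq\frac{\partial\varphi}{\partial\beta}(\beta,w)=\frac{\nu'}\beta-
\sum_ip_i(w)\Bigl(kj_i+\sum_\alpha e_{i\alpha}w_\alpha\Bigr).
$$
Hence
\begin{equation}\label{degree}
t(w)\leq\nu'/\theta<\nu+\varepsilon.
\end{equation}

Let $F=\sum c_\alpha E_\alpha$ be as in \ref{resol}. For small $\delta>0$, the
function
$$
\varphi_\delta(w)=\varphi(\beta,w)-\theta\delta\sum_\alpha c_\alpha w_\alpha
$$
attains its minimum on $\mathcal C$ at some $w^\delta$, and the $w^\delta$ stay
bounded as $\delta\to0$. We put
$$
\Theta_\delta=B'+\delta F+D(w^\delta),
$$
where $B'=\sum(1-a_\alpha)E_\alpha$ is the crepant pull-back of $B$. The
coefficient of $E_\alpha$ in $\Theta_\delta$ is
$$
1-a_\alpha+\delta c_\alpha+\frac\beta\theta\sum_ip_i(w^\delta)e_{i\alpha}
=1-\frac1\theta\,\frac{\partial\varphi_\delta}{\partial w_\alpha}(w^\delta).
$$
It equals one for $\alpha\in\Supp w^\delta$. Let $I\supset\Supp w^\delta$ be
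maximal among the sets of indices such that $E_I$ meets $\Sigma_{V'}$ and the
coefficient is one for all $\alpha\in I$. Let $Z$ be a component of $E_I$ that
meets $\Sigma_{V'}$. Suppose that $\alpha\notin I$ and that $E_\alpha$ meets
$Z\cap\Sigma_{V'}$. Then we can increase the $\alpha$-th coordinate of $w^\delta$
without leaving $\mathcal C$. So the coefficient of $E_\alpha$ is at most one, and
it is less than one by the maximality of $I$.

We take a sequence $\delta\to0$ along which $I$ and $Z$ are constant and
$w^\delta$ converges to some $w^0\in\mathcal C$. In the limit,
\begin{equation}\label{critical}
\varphi(\beta,w^0)=\Phi_0,\qquad\Supp w^0\subset I,\qquad
\frac{\partial\varphi}{\partial w_\alpha}(\beta,w^0)=0\quad(\alpha\in I).
\end{equation}
By \eqref{degree} for $w^0$, we have $t(w^\delta)<\nu+\varepsilon$ for small
$\delta$ in our sequence. Therefore
\begin{multline*}
(q+\nu)L-(K_{V'}+\Theta_\delta)\\
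\sim_{\mathbb R}\mu^*\bigl((q-\varepsilon)L-(K_V+B)\bigr)-\delta F
+\bigl(\nu+\varepsilon-t(w^\delta)\bigr)L
\end{multline*}
is ample for small $\delta$. We fix such a $\delta$. Lemma \ref{restrict} gives a
vertical $\Sigma$-pair $(Z,B_Z)$ of level $q+\nu$ subordinate to $(V,B)$.
\end{step}

\begin{step}[Sections on $Z$]\label{s5}
The variety $Z$ meets $\mu^{-1}(U)$, so we can restrict the elements of $R$ to
it. Let $d$ be the transcendence degree of $R|_Z$ over $\mathbb C$. By Step
\ref{s1}, the images of $Z\cap\mu^{-1}(U)$ under the maps given by the $R_j$,
$j\geq1$, have the same dimension. Hence $R_1|_Z$ contains $d$ algebraically
independent elements.

Put $P(m)=\chi(Z,mL-\lfloor B_Z\rfloor)$. This is an integer-valued polynomial of
degree at most $\dim V$. By the vanishing theorem, $P(m)=\dim H_m(Z,B_Z)$ for
$m\geq q+\nu$. By Lemma \ref{nonvan}, $P(m)>0$ for large $m$. By subordination,
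\begin{equation}\label{compare}
P(jk)\leq\dim R_j|_Z\qquad(j\geq j_0).
\end{equation}

Suppose that $d=0$. Then the elements of $R$ are constant on $Z$, and
\eqref{compare} shows that $P$ is the constant $1$. Let $m\geq q+\nu$. Since
$H_m(Z,B_Z)\neq0$, there is $s\in H^0(X,\cI_W\otimes\cO_X(mL))$ whose pull-back to
$Z$ is not zero. The function $(h^*s)^k\sigma^{-m}$ belongs to $R$, so it is a
nonzero constant on $Z$. Thus $s$ does not vanish at the image of a point of
$\Sigma_Z$, and $(*)$ holds.

In the rest of the proof we assume $d\geq1$ and derive a contradiction. Take
$m_1\geq q+\nu$ with $P(m_1)>0$. Multiplying a nonzero element of
$H_{m_1}(Z,B_Z)$ by sections of $jkL$ on $V$, we get
$$
P(m_1+jk)\geq\dim R_j|_Z\geq\binom{j+d}d.
$$
So $\deg P\geq d$. Multiplication by $\sigma$ shows that $P(jk)$ is nondecreasing
for $j\geq j_0$. By the Claim and \eqref{compare}, there is a positive integer $l$
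such that
\begin{equation}\label{volume}
b:=l+d\leq b_0\qquad\text{and}\qquad d!\,\dim R_l|_Z\geq(\eta kb)^d.
\end{equation}
\end{step}

\begin{step}[Variation at a general point of $Z$]\label{s6}
Choose $\psi_1,\dots,\psi_d\in R_1$ that are algebraically independent on $Z$. Let
$Z^\circ$ be the dense open set of points of $Z\cap\mu^{-1}(U)$ that lie on no
$E_\alpha$ with $\alpha\notin I$ and at which the differentials of the
$\psi_i|_Z$ are linearly independent. In this step we show that, for every
$z\in Z^\circ$, there is a valuation $v_z$ whose center on $V$ contains $\mu(z)$
and such that
\begin{equation}\label{better}
\min_{\mathbf g}\Phi(\beta,v_z,\mathbf g)<\Phi_0
\qquad\text{and}\qquad\lambda_{1,1}(v_z)>0.
\end{equation}

We take regular parameters $(y,x,x')$ of $V'$ at $z$. Here $y_\alpha$ is a local
equation of $E_\alpha$ for $\alpha\in I$, $x_i=\psi_i-\psi_i(z)\in R_1$ for
$1\leq i\leq d$, and $x'$ stands for the remaining parameters. We order the
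monomials $y^\xi x^ux'^{\xi'}$ by comparing first $\langle w^0,\xi\rangle$, then
$|\xi|$, then $|u|$, and finally the whole exponents lexicographically. This is a
monomial order, and hence a well-order. For $0\neq g\in R$, let $\init(g)$ be the
least exponent in the Taylor expansion of $g$ at $z$. Then
$\init(gg')=\init(g)+\init(g')$. By Gaussian elimination, the number of initial
exponents of a finite-dimensional space of power series equals its dimension. So
there is a frame $\mathbf g$ whose initial exponents
$\init(g_i)=(\xi_i,u_i,\xi_i')$ are distinct, and those with $j_i\leq j$ are all
the initial exponents of $R_j$. We put
$$
Q=\sum_ie^{-\beta(kj_i+\langle w^0,\xi_i\rangle)}\geq1,\qquad
\bar p_i=Q^{-1}e^{-\beta(kj_i+\langle w^0,\xi_i\rangle)}.
$$

We first prove that
\begin{equation}\label{moment}
\beta\sum_i\bar p_i|u_i|>\theta d.
\end{equation}
For $g\in R$, the function $g|_Z$ is algebraic over $\mathbb C(x_1,\dots,x_d)$. So
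its derivatives with respect to $x'$ vanish, and its expansion involves only $x$.
The monomials without $y$ precede all the others. Thus, if $g|_Z\neq0$, then
$\init(g)=\init(g|_Z)$ has the form $(0,u,0)$. Let $\Lambda\subset\mathbb N^d$ be
the set of the $u$ obtained in this way from $g\in R_l$. Then
$\#\Lambda=\dim R_l|_Z$. For fixed $(\xi,\xi')$, put
$$
\Gamma_j=\{u\mid(\xi,u,\xi')\in\init(R_j\setminus\{0\})\}.
$$
The products of distinct $x_i$ lie in $R_d$. Therefore
$\Gamma_j+\Lambda+\{0,1\}^d\subset\Gamma_{j+b}$. By \eqref{volume}, Lemma
\ref{count} applies with $\gamma=\eta kb$ and $\rho=e^{-\beta k}$. We multiply its
conclusion by $e^{-\beta\langle w^0,\xi\rangle}/Q$, which is at most one, and sum
over $(\xi,\xi')$. Using \eqref{tail}, we obtain
$$
\sum_i\bar p_i|u_i|+\frac d2\geq
\frac{d\eta kb}{e^{\beta kb}-1}\bigl(1-\rho^{J-b+1}N\bigr)
\geq\frac{d\eta^2kb}{e^{\beta kb}-1}.
$$
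Now \eqref{moment} follows from \eqref{beta0}.

For $\tau,\zeta\geq0$, let $v_{\tau,\zeta}$ be the monomial valuation that gives
weight $w^0_\alpha+\tau$ to $y_\alpha$, weight $\tau\zeta$ to each $x_i$, and weight
zero to $x'$. Since $z$ lies on no $E_\alpha$ with $\alpha\notin I$,
$$
A(v_{\tau,\zeta})=\sum_{\alpha\in I}a_\alpha(w^0_\alpha+\tau)+d\tau\zeta.
$$
The value of $v_{\tau,\zeta}$ on a power series is computed by the finitely many
exponents of the series that are minimal for the coordinatewise order. Hence, if
$\zeta\geq0$ is small and then $\tau\geq0$ is small,
$$
v_{\tau,\zeta}(g_i)=\langle w^0,\xi_i\rangle+\tau(|\xi_i|+\zeta|u_i|)
\qquad(1\leq i\leq N).
$$
Thus, as $\tau\to0$,
\begin{equation}\label{variation}
\Phi(\beta,v_{\tau,\zeta},\mathbf g)=\Phi(\beta,v_{0,0},\mathbf g)
+\tau\Xi+\tau\zeta\Bigl(\theta d-\beta\sum_i\bar p_i|u_i|\Bigr)+o(\tau),
\end{equation}
where $\Xi=\theta\sum_{\alpha\in I}a_\alpha-\beta\sum_i\bar p_i|\xi_i|$.

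For small $\tau\geq0$, the frame $\mathbf g$ is adapted to $v_{\tau,0}$. Indeed, in
a linear combination of the $g_i$, the least of the initial monomials involved
does not cancel, and it has the least $v_{\tau,0}$-weight among them. Let
$\mathbf 1_I$ be the indicator vector of $I$. By Step \ref{s3} and
\eqref{critical},
$$
\Phi_0\leq\Phi(\beta,v_{\tau,0},\mathbf g)\leq\Phi(\beta,v_{\tau,0},\mathbf f)
=\varphi(\beta,w^0+\tau\mathbf 1_I)=\Phi_0+o(\tau).
$$
The first inequality holds because the center of $v_{\tau,0}$ contains $\mu(Z)$,
which meets $\Sigma_V$. Hence $\Phi(\beta,v_{0,0},\mathbf g)=\Phi_0$ and $\Xi=0$. By
\eqref{moment} and \eqref{variation}, we get
$\Phi(\beta,v_{\tau,\zeta},\mathbf g)<\Phi_0$ for suitable small $\zeta,\tau>0$. We
put $v_z=v_{\tau,\zeta}$. As $v_z(x_1)>0$, both parts of \eqref{better} hold.
\end{step}

\begin{step}[Specialization to $\Sigma$]\label{s7}
By \eqref{jump} and \eqref{better}, for each $z\in Z^\circ$ we can choose a
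positive rational number $a\geq A(v_z)$ and rational numbers
$0\leq\lambda_{j,i}\leq\lambda_{j,i}(v_z)$, not all zero, such that
\begin{equation}\label{rational}
\theta a+\log\sum_j\kappa_j\sum_ie^{-\beta\lambda_{j,i}}+\nu'\log\beta<\Phi_0.
\end{equation}
There are countably many possible choices, and $Z^\circ$ is not a countable union
of proper closed subsets. So one choice works for all $z$ in a Zariski dense
subset $Z^*$ of $Z$. We fix it.

Below, $(j,i)$ runs over the indices with $\lambda_{j,i}>0$. Let $\mathcal G$ be
the product of the Grassmannians of $i$-dimensional subspaces of $R_j$. Choose a
positive integer $M$ such that every $M/\lambda_{j,i}$ is an integer, and an
integer $e$ with $e\geq jM/\lambda_{j,i}$ for every $(j,i)$. For
$G=(G_{j,i})\in\mathcal G$, let $\mathfrak a_G\neq0$ be the base ideal of
$$
\sigma^e\sum_{j,i}G_{j,i}^{\,M/\lambda_{j,i}}\subset H^0(V,ekL),
$$
where a power of a subspace means the span of the products. If the center of $v$
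meets $U$, then
\begin{equation}\label{ideal}
v(\mathfrak a_G)\geq M\quad\Longleftrightarrow\quad
v(G_{j,i})\geq\lambda_{j,i}\ \text{ for all }(j,i).
\end{equation}
By the last paragraph of \ref{resol}, the set
$$
\mathcal N=\{(y,G)\in V\times\mathcal G\mid
(V,B,\mathfrak a_G^{a/M})\text{ is not sub klt at }y\}
$$
is constructible. For $z\in Z^*$, there is $G$ with $v_z(\mathfrak a_G)\geq M$, by
\eqref{ideal}. Then $A(v_z)\leq(a/M)v_z(\mathfrak a_G)$, so that
$(\mu(z),G)\in\mathcal N$ by \ref{vals}. Since $\mathcal G$ is projective, the image
in $V$ of the closure of $\mathcal N$ contains $\mu(Z)$. Hence this closure
contains a point $(y_0,G_0)$ with $y_0\in\Sigma_V$.

Take a morphism from a smooth affine curve $T$ to $V\times\mathcal G$ that sends a
point $0$ to $(y_0,G_0)$ and sends general points into $\mathcal N$. The pull-backs
of the universal subbundles to $T$ are globally generated, so Lemma \ref{semi}
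applies to the resulting family of ideals. We obtain a prime divisor $E$ over $V$
whose center meets $\Sigma_V$ and such that
$$
0<A(E)\leq\frac aM\ord_E(\mathfrak a_{G_0}).
$$
Let $v$ be the multiple of $\ord_E$ with $v(\mathfrak a_{G_0})=M$. Then
$A(v)\leq a$, and $\lambda_{j,i}(v)\geq\lambda_{j,i}$ for all indices by
\eqref{ideal}. By \eqref{jump} and \eqref{rational}, we have
$\Phi(\beta,v,\mathbf g)<\Phi_0$ for a frame $\mathbf g$ adapted to $v$. This
contradicts the definition of $\Phi_0$.
\end{step}

Therefore $d=0$, and $(*)$ holds by Step \ref{s5}.
\end{proof}

The following example justifies Remark \ref{rem-sharp}.

\begin{ex}\label{sharp}
Let $n\geq1$ and let $a,b\geq2$ be coprime. Consider
$$
X=\{x_1^{ab}+\dots+x_n^{ab}+y^b+z^a=0\}\subset\mathbb P(1,\dots,1,a,b),
$$
where $\deg y=a$ and $\deg z=b$. The punctured affine cone over $X$ is smooth and
$\mathbb C^*$ acts freely on it. So $X$ is a smooth projective $n$-fold and
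$L=\cO_X(1)$ is an ample line bundle. Put $m=ab-a-b$. By adjunction,
$K_X\sim(m-n)L$. The sections of $mL$ are the weighted forms of degree $m$, and no
monomial in $y$ and $z$ has degree $m$. Hence the point $x_1=\dots=x_n=0$ of $X$ is
a base point of $|mL|$. For $\varepsilon>0$, put $q=m-n+\varepsilon$. Then
$qL-K_X$ is ample, $W=\emptyset$, $\nu=n$, and $m=q+\nu-\varepsilon$.
\end{ex}

It remains to deduce the special cases stated in Section \ref{sec1}.

\begin{proof}[Proof of Theorems \ref{rf}, \ref{lc}, and \ref{pairs}]
Theorem \ref{rf} follows from Theorem \ref{main} (ii) with $W=X_{-\infty}$, since
$T^L$ is empty exactly when $T$ is. For a normal variety $X$ and an effective
$\Delta$, a resolution with the crepant pull-back of $\Delta$ makes
$[X,K_X+\Delta]$ a quasi-log scheme. Its non-qlc locus is $\Nlc(X,\Delta)$, and its
qlc strata are $X$ and the lc centers (see the end of \cite[Section 4]{f-rf}). We
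have $\nu\leq n$. So Theorem \ref{pairs} follows from Theorem \ref{main} (ii), and
Theorem \ref{lc} is its case $W=\emptyset$.
\end{proof}

\end{document}
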